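\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\fS}{\mathfrak S}
\newcommand{\hK}{\widehat K}
\newcommand{\hV}{\widehat V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}

\title[P\'olya's inequality for the logarithmic Laplacian]{P\'olya's inequality for the logarithmic Laplacian in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in all sufficiently high dimensions, the Dirichlet eigenvalue counting function of $\frac12\log(-\Delta)$ on an arbitrary open set of finite measure stays below its Weyl term, with a remainder proportional to a heat content. P\'olya's inequality for $(-\Delta)^s$ follows for every $s>0$, in a range of dimensions that does not depend on $s$. In dimensions one and two these statements are known to be false.
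\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the number of Dirichlet eigenvalues of the logarithmic Laplacian $\log(-\Delta)$, which was introduced on domains by Chen and Weth \cite{CW}. For an open set $\Omega\subset\R^d$ of finite measure, let $\mathcal H=\frac12\log(-\Delta)$ be the self-adjoint operator in $L^2(\Omega)$ given by the closure of the form
$$
u\mapsto(2\pi)^{-d}\int_{\R^d}\log|\xi|\,|\widehat u(\xi)|^2\,d\xi,\qquad u\in C_c^\infty(\Omega),
$$
where $\widehat u(\xi)=\int e^{-ix\xi}u(x)\,dx$. Its spectrum consists of eigenvalues $\lambda_k(\Omega)\to\infty$, and $N(\lambda)$ denotes the number of those below $\lambda$. With $B_d$ the unit ball, Laptev and Weth \cite{LW} proved that
\begin{equation}\label{LWbound}
N(\lambda)\le e\,\frac{|B_d|\,|\Omega|}{(2\pi)^d}\,e^{d\lambda},\qquad
\lim_{\lambda\to\infty}e^{-d\lambda}N(\lambda)=\frac{|B_d|\,|\Omega|}{(2\pi)^d}.
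\end{equation}

Whether the factor $e$ can be removed is the logarithmic form of P\'olya's problem. It is also its strongest form among the powers of the Laplacian. Indeed, Jensen's inequality and the min-max principle give
\begin{equation}\label{jensen}
\lambda_k^{(s)}(\Omega)\ge e^{2s\lambda_k(\Omega)},\qquad s>0,
\end{equation}
for the eigenvalues $\lambda_k^{(s)}(\Omega)$ of the form $(2\pi)^{-d}\int|\xi|^{2s}|\widehat u|^2$ on $C_c^\infty(\Omega)$.

For $s=1$, P\'olya's inequality has been proved for tiling domains \cite{P}, certain products \cite{L}, balls \cite{FLPS} and simply connected planar domains \cite{TW}. For general sets, the method of Berezin, Li and Yau \cite{B,LY}, which underlies \eqref{LWbound}, loses a constant factor; see \cite{S,WX} for recent improvements of that factor. For $s<1$ the inequality is more fragile. Kwa\'snicki, Laugesen and Siudeja \cite{KLS} showed that it fails on an interval for all $s\in(0,1)$, and on a disc for small $s$. By \eqref{jensen} it therefore fails for $\mathcal H$ if $d\le2$.

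We show that this is a low-dimensional phenomenon. Let
$$
P_\tau(\Omega)=\int_{\R^d\setminus\Omega}e^{\tau\Delta}1_\Omega\,dx
$$
be the heat that has left $\Omega$ at time $\tau$. Our main result, Theorem \ref{main}, provides absolute constants $d_0$ and $c_0>0$ such that
\begin{equation}\label{mainineq}
N(\lambda)\le\frac{|B_d|}{(2\pi)^d}\,e^{d\lambda}\bigl(|\Omega|-c_0P_\tau(\Omega)\bigr),\qquad \tau=\tfrac d2e^{-2\lambda},
\end{equation}
for all $d\ge d_0$, all $\lambda\in\R$ and all open sets $\Omega\subset\R^d$ of finite measure. The proof does not give a numerical value of $d_0$.

Section \ref{prelim} contains the estimates which use the dimension. After a rotation, the low frequency part of $1_\Omega$ depends only slowly on twelve of the variables. In Section \ref{reduction} we pass to a Schr\"odinger operator in these variables with an operator-valued potential, in the spirit of \cite{L,LWe}. The potential has a strong part and a weak part. The weak part comes, for instance, from holes in $\Omega$ that are much smaller than the wavelength.

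In Section \ref{trace} we prove a Berezin inequality with remainder for the strong part; compare \cite{FLP} for the Dirichlet Laplacian. In Section \ref{intertwine} we map the strong part approximately to a constant potential. This uses a block tridiagonal cut-off of the kind familiar from Voiculescu's quasicentral approximate units \cite{V}.

In Section \ref{counting} we count eigenvalues by the matrix Pr\"ufer method \cite{A}. The idea of obtaining the exact Weyl constant as the total phase of a unitary path appears, for a different path, in the work of Tang and Wang \cite{TW}.

This one-dimensional count does not account for the weak part. Small holes reduce $|\Omega|$, but a standing wave might vanish at all of them. In Section \ref{back} we show that most waves cannot do so. The proof is based on Kato's smoothness method \cite{K} and is modelled on interaction Morawetz estimates such as those of \cite{PV}.

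In Section \ref{polya} we combine these results and deduce P\'olya's inequality for $(-\Delta)^s$.

\section{Preliminaries and a calculus of boundary terms}\label{prelim}

In Sections \ref{prelim}--\ref{back} we fix a sequence of dimensions $d\to\infty$ and, for each of them, a nonempty bounded open set $\Omega\subset\R^d$. We put $N=N(\frac12\log\frac d2)$ and suppress the dependence on $d$. All statements are meant for large $d$. The letters $c,C$ denote positive absolute constants. The symbols $o$ and $O$ refer to $d\to\infty$ with all other parameters fixed. Schatten norms are denoted by $\|\cdot\|_p$, and $D=-i\nabla$.

Let $\chi=1_\Omega$, $\bar\chi=1-\chi$, $d\mu_0=(2\pi)^{-d}|\widehat\chi(\eta)|^2d\eta$, and
$$
P=P_1(\Omega)=\int(1-e^{-|\eta|^2})\,d\mu_0,\qquad
\omega=\frac{|B_d|}{(2\pi)^d}\Bigl(\frac d2\Bigr)^{d/2},\qquad M=\omega P.
$$
Our goal is the bound $N\le\omega|\Omega|-cM$.

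Write $x=(y,z)\in\R^{12}\times\R^{d-12}$ and $y=(t,y')\in\R\times\R^{11}$. The mean of $|\eta_y|^2/|\eta|^2$ over all rotations is $12/d$. We may therefore rotate $\Omega$ so that
\begin{equation}\label{rot}
\int(1-e^{-|\eta|^2})\frac{|\eta_y|^2}{|\eta|^2}\,d\mu_0=o(P).
\end{equation}
Let $K=\frac d2+\Delta_z$, and regard $\chi$ as a function of $y$ whose values are projections in $L^2(\R^{d-12})$. In polar coordinates,
\begin{equation}\label{dos}
(2\pi)^{12-d}\!\int\! f(\tfrac d2-|\xi_z|^2)\,d\xi_z=\omega\!\int\! f(\kappa)\nu(\kappa)\,d\kappa,\qquad
\nu(\kappa)=\nu_d\bigl(1-\tfrac{2\kappa}d\bigr)_+^{d/2-7},
\end{equation}
where $\nu_d\to(4\pi)^6$. Thus $\nu(\kappa)\le Ce^{-\kappa/2}$ for $\kappa\ge0$ and $\nu(\kappa)\le Ce^{-\kappa}$ for $\kappa\le0$. With $L=(2\pi)^{-12}|B_{12}|$ we have
\begin{equation}\label{weyl}
L\int\Tr\chi K_+^6\,dy=\omega|\Omega|.
\end{equation}
We fix a smooth nondecreasing function $\vartheta$ with $\vartheta=0$ on $(-\infty,\frac12]$ and $\vartheta=1$ on $[1,\infty)$.

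\begin{lem}\label{geom}
{\rm(i)} There is a smooth function $\tilde\chi$ with $\|\chi-\tilde\chi\|_{L^1}+\|\nabla\tilde\chi\|_{L^1}\le CP$ and $\|\nabla_y\tilde\chi\|_{L^1}=o(P)$.

{\rm(ii)} If $f$ is real, locally Lipschitz and vanishes on $(-\infty,-d/4]$, then
$$
\int\|[\chi,f(K)]\|_2^2\,dy\le CM\int(f^2+f'^2)\,\nu\,d\kappa .
$$

{\rm(iii)} $\int\|1(K\le-1)\,\chi\,1(K\ge2)\|_2^2\,dy\ge cM$.
\end{lem}

\begin{proof}
(i) Let $\tilde\chi=\vartheta(e^\Delta\chi+\frac14)$. Both $\chi-\tilde\chi$ and $\nabla\tilde\chi$ vanish outside the set $\{|\chi-e^\Delta\chi|\ge\frac14\}$, whose measure is at most $16P$. Moreover $\|\nabla e^\Delta\chi\|_{L^2}^2\le P$, and $\|\nabla_ye^\Delta\chi\|_{L^2}^2=o(P)$ by \eqref{rot}. Now use the Cauchy--Schwarz inequality.

(ii) With $F(\xi_z)=f(\frac d2-|\xi_z|^2)$, the left side equals
$$
(2\pi)^{12-d}\int\|F(\cdot+\eta_z)-F\|_{L^2}^2\,d\mu_0 .
$$
The integrand is at most $4\|F\|_{L^2}^2$. Since $F$ is radial, it is also at most $|\eta|^2\|\nabla F\|_{L^2}^2/(d-12)$. The claim follows from \eqref{dos}.

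(iii) $P_\tau(\Omega)$ is the mean of $\frac12\|\chi-\chi(\cdot+\sqrt\tau h)\|_{L^1}$ over a Gaussian vector $h$. The triangle inequality gives
$$
P\le4P_{1/16}(\Omega)\le\tfrac12P+4\mu_0\{|\eta|\ge1\}.
$$
Together with \eqref{rot} this yields $\mu_0\{|\eta_z|\ge\frac12\}\ge cP$. If $|\eta_z|\ge\frac12$, $\ 2\le\frac d2-|\xi_z|^2\le3$ and $\xi_z\cdot\eta_z\ge4|\eta_z|$, then $\frac d2-|\xi_z+\eta_z|^2\le-1$. These $\xi_z$ fill a fixed fraction of the shell, since a coordinate on the shell is asymptotically normal with variance $\frac12$. By \eqref{dos}, the claim follows.
\end{proof}

Let $A\ge2$ be a large parameter and $S=60A$. We work in the space $\cG=\Ran1(K\ge-2S)$ and put
$$
\psi=\vartheta(K+S+2),\qquad\psi_0=\vartheta(K+S+1),\qquad\Gamma(y)=\psi\bar\chi\psi .
$$
Then $0\le\Gamma\le1$. If $f$ vanishes on $(-\infty,0)$, then
\begin{equation}\label{leak}
\Tr\Gamma(1-\Gamma)f(K)^2=\|(1-\psi^2)^{1/2}\chi f(K)\|_2^2\le\|[\chi,f(K)]\|_2^2 .
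\end{equation}

For a family $X(y)$ of operators in $\cG$, depending also on $d$, we set
$$
\|X\|_{k,p}=\Bigl(\frac1M\int\|\la K\ra^kX(y)\la K\ra^k\|_p^p\,dy\Bigr)^{1/p},\qquad\la K\ra=1+K^2 .
$$
Let $\fS$ be the class of families with $\limsup_{d\to\infty}\|X\|_{k,p}<\infty$ for all $k\ge0$ and $1\le p<\infty$. These are the terms of boundary size. We write $X\equiv X'$ if $X-X'\in\fS$. A family is \emph{tame} if it is a polynomial in $K$ and in uniformly bounded families $Z$ with $[K,Z]\equiv0$.

\begin{lem}\label{calc}
{\rm(i)} If $Z$ is tame and $X\in\fS$, then $ZX,\,XZ\in\fS$.

{\rm(ii)} Let $Z_1,Z_2$ be tame and self-adjoint, and let $f'\in C_c^\infty(\R)$. Then $Z_1X\equiv XZ_2$ implies $f(Z_1)X\equiv Xf(Z_2)$. In particular $f(Z_1)$ is tame.

The norm $\|\cdot\|_{k,p}$ of the resulting element of $\fS$ is bounded in terms of finitely many norms $\|\cdot\|_{k',p'}$, $p'\ge p$, of $X$ in {\rm(i)} and of $Z_1X-XZ_2$ in {\rm(ii)}.
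\end{lem}

\begin{proof}
Part (i) follows from $[K^k,Z]\in\fS$ and H\"older's inequality. If $Z$ is tame and self-adjoint, Duhamel's formula bounds the norms $\|\cdot\|_{0,p}$ of the iterated commutators of $K$ with $e^{i\tau Z}$ by polynomials in $|\tau|$. Hence (i) also holds for $e^{i\tau Z}$, with polynomially growing constants. Now (ii) follows from
\begin{equation}\label{duhamel}
f(Z_1)X-Xf(Z_2)=\int_\R\frac{\widehat{f'}(\tau)}{2\pi}\int_0^1e^{ir\tau Z_1}(Z_1X-XZ_2)e^{i(1-r)\tau Z_2}\,dr\,d\tau .\qedhere
\end{equation}
\end{proof}

Divide $\R^{12}$ into a grid of cubes $Q$ of side $\ell\ge4$, and let $\bar\Gamma$ be equal, on each cube, to the mean of $\Gamma$ over that cube.

\begin{lem}\label{gamma}
We have $[K,\Gamma]\equiv0$ and $\Gamma^2\equiv\psi^2\Gamma$. For $h\in\{-\ell,0,\ell\}^{12}$ we have $\bar\Gamma(\cdot+h)\equiv\Gamma$, with bounds independent of $\ell$. Finally, $\|\Gamma-\bar\Gamma\|_{k,p}\to0$ for all $k$ and all $p>1$.
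\end{lem}

\begin{proof}
For each family $X$ in question, $\la K\ra^{-1}X\la K\ra^{-1}$ is uniformly bounded. By complex interpolation it suffices to bound the norms $\|\cdot\|_{k,1}$ and to show that $\|\Gamma-\bar\Gamma\|_{0,2}\to0$.

Let $f=\la K\ra^k\psi$. For a function $b$ and a vector field $\mathbf b$ on $\R^d$, a factorization into two Hilbert--Schmidt operators and \eqref{dos} give
$$
\int\|fbf\|_1\,dy=O(\omega\|b\|_{L^1}),\qquad\int\|f\,\mathbf b\cdot\nabla_zf\|_1\,dy=O(\omega\|\mathbf b\|_{L^1}).
$$
In the second bound we used that a single component of $\xi_z$ has mean square at most one on the spheres involved. Write $\chi=\tilde\chi+(\chi-\tilde\chi)$ and $[K,\tilde\chi]=\nabla_z\cdot(\nabla_z\tilde\chi)+(\nabla_z\tilde\chi)\cdot\nabla_z$. Lemma \ref{geom}(i) then shows that $[K,\Gamma]\equiv0$ and
$$
\|\Gamma(\cdot+h)-\Gamma\|_{k,1}\le O(1)+o(1)|h|\qquad\text{uniformly in }h.
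$$
Averaging gives the claim about $\bar\Gamma(\cdot+h)$. Next,
$$
\la K\ra^k\Gamma(\psi^2-\Gamma)\la K\ra^k=f\bar\chi\psi^2\chi f=[f,\bar\chi]\,[\psi^2,\chi]f+\bar\chi f[\psi^2,\chi]f .
$$
The first term is bounded by Lemma \ref{geom}(ii), and the second by \eqref{duhamel} and the bound for $f[K,\chi]f$.

Finally, the intersection of the ball $|\xi_z|^2\le\frac d2+2S$ with its translate by $\eta_z$ lies in a ball of squared radius $\frac d2+2S-\frac14|\eta_z|^2$. Hence
$$
\|\Gamma(\cdot+h)-\Gamma\|_{0,2}^2\le\frac{O(1)}P\int\min\{1,|h|^2|\eta_y|^2\}\,e^{-|\eta_z|^2/8}\,d\mu_0 .
$$
By \eqref{rot} this tends to zero, uniformly for bounded $h$.
\end{proof}

\section{Reduction to an operator-valued potential}\label{reduction}

Fix $\theta\in(0,\frac12)$. Let $\beta(r)=\sqrt r\,\vartheta(r/\theta)$ and $g=(K-A)\vartheta(K-A)$, so that $K\le A+1+g^2$. We split $\Gamma$ into a strong part $\Gamma_0=\beta(\Gamma)^2$ and a weak part $\Gamma_1=\Gamma-\Gamma_0$, which satisfies
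\begin{equation}\label{weak}
0\le\Gamma_1\le\Gamma\,1(\Gamma<\theta)\le2\Gamma(1-\Gamma).
\end{equation}
We also define
$$
V=2A\Gamma_0+\Gamma_0g^2\Gamma_0=G^*G,\qquad G=\binom{\sqrt{2A}\,\beta(\Gamma)}{g\Gamma_0}.
$$

Let $\mathsf e(\xi)=|\xi|^2-\frac d2$ and $\mathsf l(\xi)=\frac d2\log(2|\xi|^2/d)$. The form $\mathfrak h[u]=\la u,\mathsf l(D)u\ra$ is negative definite on an $N$-dimensional subspace of $C_c^\infty(\Omega)$. To $u\in C_c^\infty(\Omega)$ we associate
$$
v=(\zeta\varphi)(D)u,\qquad\varphi=1-\vartheta(\mathsf e/S),\quad\varphi_0=1-\vartheta(|\xi|),\quad\zeta=(\mathsf l/\mathsf e+\varphi_0)^{1/2}.
$$
This is a smooth $\cG$-valued function of $y$, and $v=\psi_0v=\psi v$.

For an operator $Y$ with an operator-valued kernel $Y(y,\tilde y)$ we put
$$
\tn Y^2=\iint(1+|y-\tilde y|^2)^2\,\|Y(y,\tilde y)\|_2^2\,dy\,d\tilde y .
$$
This norm is equivalent to the sum of the Hilbert--Schmidt norms of $Y$ and of its first and second commutators with the coordinates $y_j$. Let $\varphi_1=1-\vartheta(\mathsf e/2S)$. Then $v=\varphi_1(D)v$, and $|\xi_y|^2\le K+2S$ on the support of $\varphi_1$. Hence, for every family $X(y)$ and $|\alpha|\le1$,
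\begin{equation}\label{local}
X\partial_y^\alpha v=Yv\quad\text{with}\quad\tn Y^2\le C\int\|X(K+3S)^5\|_2^2\,dy .
\end{equation}

\begin{prop}\label{reduce}
There is an operator $Y$ with $\tn Y^2\le Ce^{-cA}M$ such that
$$
\mathfrak h[u]\ge\|\nabla_yv\|^2+\la v,(-K+4V+8A\Gamma_1)v\ra-\|Yv\|^2
$$
for all $u$ in a subspace of $C_c^\infty(\Omega)$ of codimension at most $Ce^{-cA}M$.
\end{prop}

\begin{proof}
We omit the argument $D$ of multipliers. Let $\varpi=1-\varphi^2+\varphi_0$. Since $\mathsf l-\mathsf e\zeta^2\varphi^2=\mathsf l(1-\varphi^2)-\mathsf e\varphi_0\ge20A\varpi$, we have
$$
\mathfrak h[u]\ge\|\nabla_yv\|^2-\la v,Kv\ra+20A\la u,\varpi u\ra .
$$
As $\bar\chi u=0$, we have $\bar\chi v=-\bar\chi(1-\varphi)u+\bar\chi[(\zeta-1)\varphi,\chi]u$ and $\bar\chi gv=\bar\chi[g\zeta\varphi,\chi]u$. Using also $\Gamma_0^2\le\Gamma$, we obtain
\begin{align*}
8A\la v,\Gamma v\ra&\le16A\la u,\varpi u\ra+16A\|[(\zeta-1)\varphi,\chi]u\|^2,\\
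4\|g\Gamma_0v\|^2&\le8\|[g\zeta\varphi,\chi]u\|^2+8\|[g,\Gamma_0]v\|^2 .
\end{align*}
The left sides add up to $\la v,(4V+8A\Gamma_1)v\ra$. It remains to treat the three commutators.

Let $\tilde g=g(K+3S)^5$. Since $g$ is a nondecreasing function of $K$, and $\beta^2$ has an absolute Lipschitz constant,
$$
\|[g,\Gamma_0](K+3S)^5\|_2\le\|[\tilde g,\Gamma_0]\|_2\le C\|[\tilde g,\Gamma]\|_2\le C\|[\tilde g,\chi]\|_2 .
$$
By Lemma \ref{geom}(ii) and \eqref{local}, the last commutator has the required form.

For a multiplier $F(\xi)$, the proof of Lemma \ref{geom}(ii) gives
$$
\tn{[F,\chi]}^2\le\frac{CP}{(2\pi)^d}\sum_{|\alpha|\le2}\Bigl(\|\partial_{\xi_y}^\alpha F\|_{L^2}^2+\sup_{|\eta|=1}\|\eta\cdot\nabla\partial_{\xi_y}^\alpha F\|_{L^2}^2\Bigr).
$$
For both of our multipliers the ball $|\xi|^2<d/4$ contributes $o(M)$. Indeed, its volume is an exponentially small fraction of $(2\pi)^d\omega$, and the singularity at the origin has fixed order. On the rest of the support of $\varphi$, the function $\zeta$ depends only on $\mathsf e$, with $\zeta-1=O(|\mathsf e|/d)$ and derivatives $O(1/d)$. By \eqref{dos}, the bound is $o(M)$ for $F=(\zeta-1)\varphi$ and at most $Ce^{-cA}M$ for $F=g\zeta\varphi$. So the first two commutator terms add up to $\|Y_0u\|^2$ with $\tn{Y_0}^2\le Ce^{-cA}M$.

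Finally, $u=\varpi u+F_0v$, where $F_0=(\varphi-\varphi_0)/\zeta$ satisfies $|\partial_{\xi_y}^\alpha F_0|\le C\la\xi_y\ra$ for $|\alpha|\le2$. To remove this weight, restrict $F_0$ smoothly to $|\xi_y|^2\le2(K+3S)$, which does not change it, and note that the kernel of $[F,\chi]F_0$ in Fourier variables is
$$
(2\pi)^{-d}\,\widehat\chi(\eta)\bigl(F(\xi+\eta)-F(\xi)\bigr)F_0(\xi).
$$
Split the derivatives of $F_0$ into their parts on $K\le A$ and on $K>A$. The first parts are bounded by $CS$. The second parts have $L^4$ norm at most $Ce^{-cA}((2\pi)^d\omega)^{1/4}$ by \eqref{dos}. The above bounds for $F$ and its derivatives hold equally in $L^4$, with the same normalization. H\"older's inequality therefore gives $\tn{Y_0F_0}^2\le Ce^{-cA}M$. Moreover, $\|Y_0\varpi u\|^2\le\|\varpi u\|^2\le\la u,\varpi u\ra$ on a subspace of codimension at most $\|Y_0\|_2^2$. This completes the proof.
\end{proof}

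\section{A trace bound with remainder}\label{trace}

Let $\bar G$ and $\bar V$ be obtained from $G$ and $V$ by replacing $\Gamma$ with $\bar\Gamma$, and put
$$
W=K-2\bar V .
$$
This family is tame, with bounds independent of $\ell$, and it has a constant value $W_Q$ on each cube. By Lemmas \ref{calc} and \ref{gamma}, all norms $\|\cdot\|_{k,p}$ of $Z_0=4(G-\bar G)^*(G-\bar G)$ tend to zero, and
\begin{equation}\label{freeze}
K-4V-Z_0\le W\le K-V+Z_0 .
\end{equation}

Let $j_r(w)=\vartheta(w+r)$. The same lemmas give $\bar\Gamma W\equiv W_\infty\bar\Gamma$, where
$$
W_\infty=K-4A\beta(\psi^2)^2-2\beta(\psi^2)^4g^2\le-2 .
$$
Consequently $\bar\Gamma j_2(W)\equiv j_2(W_\infty)\bar\Gamma=0$. Since $\beta$ vanishes near zero,
\begin{equation}\label{wall}
\bar Gj_2(W)\equiv0,\qquad\la K\ra^kj_2(W)\equiv\la W\ra^kj_2(W).
\end{equation}
Note also that $W-W_\infty$ is compact and vanishes for large $|y|$. Hence $j_2(W)$ has finite rank and compact support in $y$.

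\begin{prop}\label{berezin}
We have
$$
L\int\Tr W_+^6\,dy\le\omega|\Omega|-cM+\frac CAM+C\int\Tr\Gamma_1K_+^6\,dy+o(M).
$$
\end{prop}

\begin{proof}
For $\tau\ge0$ let $\rho=1(W>\tau)$ and $F=(K-\tau)_+$. By \eqref{freeze},
$$
\Tr W_+^6\le30\int_0^\infty\Tr\rho(K-\tau-V)\,\tau^4\,d\tau+6\Tr W_+^5Z_0,
$$
and the integral of the last term over $y$ is $o(M)$. Write
$$
F=(1-\Gamma_0)F(1-\Gamma_0)+2\re\Gamma_0F(1-\Gamma_0)+\Gamma_0F\Gamma_0 .
$$
We have $\Gamma_0F\Gamma_0\le V-(A-1)\Gamma_0$ and
$$
2\re\Tr\rho\Gamma_0F(1-\Gamma_0)\le(A-1)\Tr\rho\Gamma_0+(A-1)^{-1}\Tr\Gamma_0F(1-\Gamma_0)F .
$$
By \eqref{leak} and \eqref{weak},
$$
\Tr\Gamma_0F(1-\Gamma_0)F\le\|\bar\chi F\chi\|_2^2+\Tr\Gamma_1F^2\le3\|[\chi,F]\|_2^2 .
$$
Since $\Tr(1-\Gamma_0)^2F=\Tr\chi F+\Tr\Gamma_1F-\Tr\Gamma_0(1-\Gamma_0)F$, we arrive at
\begin{equation}\label{ber}
\Tr\rho(K-\tau-V)\le\Tr\chi F+\Tr\Gamma_1F+\frac6A\|[\chi,F]\|_2^2-\mathcal D_\tau,
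\end{equation}
where
$$
\mathcal D_\tau=\Tr\Gamma_0(1-\Gamma_0)F+\Tr(1-\rho)(1-\Gamma_0)F(1-\Gamma_0)+\Tr\rho(K-\tau)_-\ge0 .
$$

Let now $\tau\le1$. Then $E_+=1(K\ge2)\le F$ and $E_-=1(K\le-1)\le(K-\tau)_-$. We have
\begin{gather*}
\|E_-\chi E_+\|_2^2=\|E_-\Gamma E_+\|_2^2+\Tr\Gamma(1-\Gamma)E_+,\\
E_-\Gamma E_+=E_-\Gamma_1E_+-E_-(1-\rho)(1-\Gamma_0)E_+-E_-\rho(1-\Gamma_0)E_+,
\end{gather*}
and $\Gamma(1-\Gamma)\le\Gamma_0(1-\Gamma_0)+\Gamma_1$. Therefore
$$
\|E_-\chi E_+\|_2^2\le3\mathcal D_\tau+4\Tr\Gamma_1E_+ .
$$
We integrate \eqref{ber} against $30L\tau^4\,d\tau\,dy$ and use \eqref{weyl} and Lemma \ref{geom}(ii),(iii).
\end{proof}

\section{An approximate intertwining operator}\label{intertwine}

We need three more parameters $\Lambda\ge1$, $\delta>0$ and $n\in\mathbb N$. We write $o_*(1)$ for a quantity whose absolute value has iterated upper limit zero as
$$
d\to\infty,\quad\ell\to\infty,\quad n\to\infty,\quad\delta\to0,\quad\Lambda\to\infty
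$$
in this order, with $A$ and $\theta$ fixed. A family $X\in\fS$ is \emph{small} if $\|X\|_{k,p}=o_*(1)$ for all $k$ and all $p\ge1$. It is \emph{weakly small} if this holds for $p>1$. Multiplication by $W$, by $j_r(W)$ or by any other tame family with bounds independent of $\ell,n,\delta,\Lambda$ preserves both properties. A product of two weakly small families is small.

Consider
$$
\widehat\cG=\cG\oplus\bigoplus_Q\cG,\qquad\hK=K\oplus\bigoplus_QW_Q .
$$
The operator $\hK$ does not depend on $y$. All the definitions above extend to operators from or to $\widehat\cG$, with $\hK$ in place of $K$. Let $j=j_{3/2}$.

\begin{prop}\label{J}
There is a smooth, compactly supported family of contractions $J(y):\cG\to\widehat\cG$ such that $\hK J\equiv JK$ and, with $a=JJ^*$,
\begin{enumerate}
\item[(i)] the derivatives of $J$ and the families $J^*J-j(W)^2$, $\ J^*\hK J-j(W)^2W$ and $j_1(\hK)a(1-a)j_1(\hK)$ are small;
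\item[(ii)] $\hK J-JW$, $\ [\hK,a]$ and $j_1(\hK)(1-a)J$ are weakly small;
\item[(iii)] $\int\Tr a\hK_+^6\,dy\le\int\Tr W_+^6\,dy+o_*(1)M$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X=\bar Gj_2(W)\in\fS$ and $E=1(-1\le W\le\Lambda)$. On each cube put
$$
\mathcal S_0=\Ran1(|XE|>\delta),\qquad\mathcal S_k=\mathcal S_0+W\mathcal S_0+\dots+W^k\mathcal S_0\subset\Ran E .
$$
The dimension $r(y)$ of $\mathcal S_0$ satisfies $\int r\,dy\le\delta^{-1}\|X\|_{0,1}M$. The blocks $\mathcal S_k\ominus\mathcal S_{k-1}$ have dimension at most $r$, and $W$ is tridiagonal with respect to them. Let $\Theta$ be equal to $\pi k/2n$ on the $k$-th block for $0\le k<n$, and to $\pi/2$ on $\mathcal S_{n-1}^\perp$. On the cube $Q$ define
$$
\bar J=\bigl(\sin\Theta\,j(W),\ \cos\Theta\,j(W)\bigr),
$$
where the second component is placed in the copy of $\cG$ labelled by $Q$. Then $\bar J^*\bar J=j(W)^2$. With $X_1=\bar G\sin\Theta\,j(W)$ we have
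\begin{align*}
\hK\bar J-\bar JW&=\bigl(2\bar G^*X_1+[W,\sin\Theta]j(W),\ [W,\cos\Theta]j(W)\bigr),\\
\bar J^*\hK\bar J-j(W)^2W&=2X_1^*X_1+j(W)\bigl(\sin\Theta\,W\sin\Theta+\cos\Theta\,W\cos\Theta-W\bigr)j(W).
\end{align*}

By \eqref{wall}, a weight $\la K\ra^k$ next to $1(W\ge-1)$ equals $\la W\ra^k$ up to an element of $\fS$. So on $\Ran E$ the weights only cost constants depending on $\Lambda$ and an increase of the exponent $p$. The two commutators have rank at most $(n+1)r$ and norm at most $C\Lambda/n$, so they are weakly small. The last bracket multiplies the entries of $W$ between the relevant adjacent blocks by $\cos(\pi/2n)-1$. It obeys the same rank bound and has norm at most $C\Lambda/n^2$, so it is small. Furthermore,
$$
X_1=XE\sin\Theta\,j(W)+X\,1(W>\Lambda).
$$
The first term has operator norm at most $\delta$, and is weakly small by interpolation. The second is small because $XW^k\in\fS$ for all $k$. Thus $\hK\bar J-\bar JW$ is weakly small and $\bar J^*\hK\bar J-j(W)^2W$ is small. By \eqref{wall} also $\hK\bar J\equiv\bar JK$. The norms of this difference with $p>1$ stay bounded in our iterated limit, so multiplication by $\bar J$ or $\bar J^*$ preserves smallness and weak smallness.

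Let $J$ be the convolution of $\bar J$ with a fixed smooth probability density supported in the unit ball of $\R^{12}$. The rank bound gives $\bar J\equiv(j(W),0)$. Hence $\bar J(\cdot+h)\equiv\bar J$ for $h\in\{-\ell,0,\ell\}^{12}$ by Lemmas \ref{calc} and \ref{gamma}, with bounds independent of $\ell$. The family $J-\bar J$ and the derivatives of $J$ are bounded linear combinations of these differences, and they vanish outside a fraction $C/\ell$ of each cube. So they are small, and the properties proved for $\bar J$ pass to $J$.

Now $[\hK,a]=(\hK J-JW)J^*-J(\hK J-JW)^*$ is weakly small. By Lemma \ref{calc}, so is $X_2=j_1(\hK)J-Jj_1(W)$. Since $j_1(1-j^2)=0$, we have, up to small terms,
$$
j_1(\hK)(1-a)J=X_2(1-j(W)^2),\qquad j_1(\hK)a(1-a)j_1(\hK)=X_2(1-j(W)^2)X_2^* .
$$
This proves (i) and (ii).

For (iii), integrate the inequality
$$
\kappa_+^6\le w_+^6+6w_+^5(\kappa-w)+C\la\kappa\ra^2\la w\ra^2(\kappa-w)^2
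$$
against the joint spectral measure of $J$ for left multiplication by $\hK$ and right multiplication by $W$. This gives
$$
\Tr a\hK_+^6\le\Tr W_+^6+6\Tr W_+^5(J^*\hK J-J^*JW)+C\|\la\hK\ra(\hK J-JW)\la W\ra\|_2^2 ,
$$
and (iii) follows from (i) and (ii).
\end{proof}

\section{An upper bound for the counting function}\label{counting}

We now treat $t=y_1$ as a time variable, and a dot denotes $\partial_t$. The following oscillation bound is proved in the Appendix.

\begin{lem}\label{prufer}
Let $q(t)\ge0$ and $\Delta(t)$ be self-adjoint operators in a separable Hilbert space, integrable on $[t_0,t_1]$ in trace norm, and let $Z(t)Z(t)^*\le q(t)$. Let $\mathcal V$ be a finite-dimensional space of pairs $(f,h)$ with $h\in L^2$, $\dot f=Zh$ and $f(t_0)=f(t_1)=0$, on which the form
$$
\int\bigl(\|h\|^2-\la f,(q-\Delta)f\ra\bigr)\,dt
$$
is negative definite. Then the solution of
\begin{equation}\label{riccati}
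\dot U=i(qU+Uq)+\tfrac i2(1-U)\Delta(1-U),\qquad U(t_0)=1,
\end{equation}
is unitary, and
$$
\pi\dim\mathcal V\le\int\bigl(\Tr q-\tfrac12\re\Tr\Delta(1-U)\bigr)\,dt .
$$
\end{lem}

In $L^2(\R^{11};\widehat\cG)$ we define
$$
\sigma=|D_{y'}|^2-\hK,\quad\Pi=1(\sigma<0),\quad m=\sigma_-^{1/2},\quad T=m^{1/2},\quad q_0(t)=Ta(t,\cdot)T .
$$
We set $T^{-1}=0$ on $\Ran\Pi^\perp$. For families $X(y)\ge0$, integration in the momentum gives
\begin{equation}\label{traces}
\int\Tr TXT\,dt=\pi L\int\Tr X\hK_+^6\,dy,\qquad
\int\Tr T^{-1}XT^{-1}dt=12\pi L\int\Tr X\hK_+^5\,dy .
\end{equation}

\begin{lem}\label{hankel}
We have $\int\|[m,a]\,|\sigma|^{-1/4}\|_2^2\,dt=o_*(1)M$.
\end{lem}

\begin{proof}
Let $M\mu(d\kappa,d\kappa',d\eta)$ be the joint spectral measure of $a$, regarded as a square integrable function of $y$ with Hilbert--Schmidt values, for left and right multiplication by $\hK$ and for $D_{y'}$. The left side equals
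$$
\frac M{(2\pi)^{11}}\int\!\!\int\frac{\bigl|(\sigma_1)_-^{1/2}-(\sigma_2)_-^{1/2}\bigr|^2}{|\sigma_2|^{1/2}}\,d\xi\,d\mu,\qquad\sigma_1=|\xi+\eta|^2-\kappa,\quad\sigma_2=|\xi|^2-\kappa' .
$$
Put $r=|\kappa-\kappa'|+|\eta|$ and $b=\la\kappa\ra\la\kappa'\ra$. If $r\le1$, then $|\sigma_1-\sigma_2|\le\rho:=Cbr$ on the support of the integrand, and the numerator is at most $\min\{\rho,2\rho^2/|\sigma_2|\}$. So the inner integral is at most $Cb^Cr^{3/2}$. If $r\ge1$, it is at most $Cb^C$.

By Proposition \ref{J}, $\int b^kr^2d\mu=o_*(1)$ for every $k$. Since $0\le a\le1$, we also have
$$
\|e^{i\tau\hK}a(\cdot+h)e^{-i\tau\hK}-a\|_{0,2}^2\le C\bigl(|\tau|\,\|[\hK,a]\|_{0,4/3}+|h|\,\|\nabla a\|_{0,4/3}\bigr)^{4/3}.
$$
Averaging over $|\tau|,|h|\le1/r_0$ gives $\mu\{r\ge r_0\}\le o_*(1)r_0^{-4/3}$, uniformly in $r_0>0$. Hence $\int_{r\le1}r^{7/5}d\mu=o_*(1)$, and H\"older's inequality completes the proof.
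\end{proof}

Let $\theta_d\to0$ be a positive sequence, and put
$$
\Gamma_2=\Gamma\,1(\Gamma<\theta_d)\le\Gamma_1,\qquad\hV=J\psi_0\Gamma_2\psi_0J^*,\qquad\Delta_+=2A\,T^{-1}\hV T^{-1}.
$$
Since $\psi_0\Gamma(1-\Gamma)\equiv0$ and $\hK J\equiv JK$, it follows from \eqref{weak} that
\begin{equation}\label{dust}
\|\hV\|\le\theta_d,\qquad\int\Tr\la\hK\ra^k\hV\,dy=O(M)\quad\text{for all }k .
\end{equation}
Choose $t_0<t_1$ such that $J$ is supported in $t_0<t<t_1$.

\begin{prop}\label{count}
There are unitary operators $U(t)$ in $\Ran\Pi$ with
\begin{equation}\label{U}
\int\|\dot U-i(q_0U+Uq_0)\|_1\,dt=O(M)
\end{equation}
and
$$
N\le L\int\Tr W_+^6\,dy-12AL\int\Tr\hV\hK_+^5\,dy+\frac1{2\pi}\re\int\Tr\Delta_+U\,dt+\bigl(Ce^{-cA}+o_*(1)\bigr)M .
$$
\end{prop}

\begin{proof}
In this proof, $\varepsilon$ stands for quantities of the form $Ce^{-cA}+o_*(1)$. We write $\mathcal E$ for any form $\|Yv\|^2$ with $\tn Y^2\le\varepsilon M$. Sums of such forms are of the same kind. By \eqref{local} and the polar decomposition, $|\la\partial_y^\alpha v,Xv\ra|\le\mathcal E$ if $X$ is small and $|\alpha|\le1$, and $\|Xv\|^2\le\mathcal E$ if $X$ is weakly small. Put
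$$
w=Jv,\qquad w_e=\Pi^\perp w,\qquad f=Tw .
$$
We have $W\le j(W)^2W-\frac12(1-j(W)^2)$ and $\|\nabla_{y'}v\|\ge\|J\nabla_{y'}v\|$. So Proposition \ref{reduce}, \eqref{freeze} and Proposition \ref{J}(i) give
\begin{equation}\label{step}
\mathfrak h[u]\ge\|\dot v\|^2+\la w_e,\sigma w_e\ra-\|mw\|^2+\tfrac12\|v-J^*w\|^2+8A\la v,\Gamma_2v\ra-\mathcal E
\end{equation}
on a subspace of codimension at most $\varepsilon M$. We treat the terms in turn.

\emph{The derivative.} Let $B=(1-\frac12J^*\Pi^\perp J)^{1/2}$ and $h=(B\dot v,|\dot J|^{1/2}v)$. Then
$$
\|\dot v\|^2=\|B\dot v\|^2+\tfrac12\|\Pi^\perp J\dot v\|^2\ge\|h\|^2+\tfrac14\|\dot w_e\|^2-\mathcal E .
$$
Since $B^{-2}\le1+J^*\Pi^\perp J$, we have $\dot f=TJ\dot v+T\dot Jv=Zh$ with
$$
ZZ^*\le q:=q_0+Ta\Pi^\perp aT+T|\dot J^*|T .
$$
As $\Pi^\perp aT=\Pi^\perp[a,m]T^{-1}$, Lemma \ref{hankel} and \eqref{traces} give $\int\Tr(q-q_0)\,dt\le\varepsilon M$.

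\emph{The negative term.} We have $\|mw\|^2=\la f,q_0f\ra+\|(1-a)^{1/2}mw\|^2$ and
$$
mw=amw+[m,a]w+m(1-a)Jv .
$$
By Proposition \ref{J} and Lemma \ref{hankel}, $\|(1-a)^{1/2}mw\|^2\le\la w,Rw\ra+\mathcal E$, where $R(t)\ge0$ acts at fixed $t$ and
\begin{equation}\label{R}
\int\Tr|\sigma|^{-1/4}R\,|\sigma|^{-1/4}\,dt\le\varepsilon M .
\end{equation}

\emph{The weak potential.} From $J^*\Pi w=v-(v-J^*w)-J^*w_e$ we get
$$
8A\la v,\Gamma_2v\ra\ge\la f,\Delta_+f\ra-8A\theta_d\|v-J^*w\|^2-8A\la w_e,\hV w_e\ra .
$$
Split $w_e$ at $\sigma=\sqrt{\theta_d}$. By \eqref{dust}, the last term is at most $o(1)\la w_e,\sigma w_e\ra+\la w,Rw\ra$ in absolute value, with another $R$ satisfying \eqref{R}.

\emph{The errors.} Let $\mathcal E=\|Yv\|^2$ be the sum of all errors of this kind so far. Then $\mathcal E\le2\|Y(v-J^*w)\|^2+2\|YJ^*w\|^2$. The first term is at most $\frac14\|v-J^*w\|^2$ on a subspace of codimension at most $8\|Y\|_2^2$. Let $Y_1(t,\tilde t)$ be the kernel of $YJ^*$ in the time variable. By the Cauchy--Schwarz inequality,
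$$
\|YJ^*w\|^2\le\la w,Rw\ra,\qquad R(\tilde t)=\pi\int(1+|t-\tilde t|^2)\,Y_1(t,\tilde t)^*Y_1(t,\tilde t)\,dt .
$$
This $R$ satisfies \eqref{R} as well. Indeed, the spectral measure of $-\Delta$ in $L^2(\R^{11})$ for a vector $F$ has a density bounded by $C\||y'|F\|^2$, because $|y'|^{-1}$ is $(-\Delta)$-smooth \cite{KY}. Hence
$$
\bigl\||{-\Delta}-\kappa|^{-1/4}F\bigr\|\le C\|(1+|y'|)F\|\qquad\text{for all }\kappa\in\R .
$$
We apply this, centred at $y'$ and in the spectral representation of $\hK$, to $\tilde y'\mapsto Y(y,\tilde y)J(\tilde y)^*$. It bounds the integral in \eqref{R} by $C\tn Y^2$.

Let now $R$ be the sum of all the operators satisfying \eqref{R} that have occurred. With $\Delta_-=2T^{-1}RT^{-1}$ we have $\la w,Rw\ra\le\la f,\Delta_-f\ra+2\la w_e,Rw_e\ra$. Moreover,
$$
\Tr R^{1/2}\Pi^\perp(D_t^2+\sigma)^{-1}R^{1/2}=\frac12\int\Tr R\,\Pi^\perp\sigma^{-1/2}\,dt\le\varepsilon M .
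$$
Therefore $2\la w_e,Rw_e\ra\le\frac14\la w_e,(D_t^2+\sigma)w_e\ra$ on a subspace of codimension at most $\varepsilon M$.

Inserting all this in \eqref{step}, we find
$$
\mathfrak h[u]\ge\|h\|^2-\la f,(q-\Delta)f\ra,\qquad\Delta=\Delta_++(q-q_0)-\Delta_-,
$$
on a subspace of codimension at most $\varepsilon M$. So Lemma \ref{prufer} applies with $\dim\mathcal V\ge N-\varepsilon M$. The claims follow from \eqref{riccati}, \eqref{traces}, \eqref{dust} and Proposition \ref{J}(iii).
\end{proof}

\section{A bound for the backscattering term}\label{back}

It remains to estimate $\int\Tr\Delta_+U\,dt$. For an operator $E$ in $L^2(\R^{11};\widehat\cG)$, let $E(y',\cdot)$ be its row at $y'$, that is, the map $f\mapsto(Ef)(y')$. Put
$$
|E|_1=\int\|E(y',\cdot)\|_1\,dy',\qquad|E|_\infty=\sup_{y'}\|E(y',\cdot)\| .
$$
Then $|\Tr Z^*E|\le|Z|_\infty|E|_1$ and $|EB|_1\le|E|_1\|B\|$. Let
$$
\mathcal O=\{(\xi,\kappa)\in\R^{11}\times\R:|\xi|^2<\kappa\}.
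$$
We identify a function $\gamma$ on $\mathcal O$ with the operator $\gamma(D_{y'},\hK)$.

\begin{lem}\label{morawetz}
Let $\mathcal K\subset\mathcal O$ be compact. Let $Y(t)$ be an absolutely continuous family of Hilbert--Schmidt operators with $Y=1_{\mathcal K}Y1_{\mathcal K}$, $\|Y\|\le1$, $Y(t_1)=0$ and
$$
\dot Y+i(mY+Ym)=E_1+E_2^* .
$$
Then the diagonal of its kernel satisfies
$$
\int_{t_0}^{t_1}\!\!\int\|Y(t;y',y')\|_2^2\,dy'\,dt\le C_{\mathcal K}\int_{t_0}^{t_1}(|E_1|_1+|E_2|_1)\,dt ,
$$
where $C_{\mathcal K}$ depends only on $\mathcal K$.
\end{lem}

\begin{proof}
In this proof, constants may depend on $\mathcal K$. By the Fourier transform and the spectral theorem, $Y$ is a square integrable vector-valued function of $(\xi+\eta,\kappa)$ and $(\xi,\kappa')$. The map $Y\mapsto mY+Ym$ is multiplication by
$$
\Phi=(\kappa-|\xi+\eta|^2)^{1/2}+(\kappa'-|\xi|^2)^{1/2}.
$$
This function is uniformly concave in $\xi$. So $\xi\mapsto\mathsf v=\nabla_\xi\Phi$ is injective, and its Jacobian is bounded away from zero.

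Fix a coordinate $p=\xi_j$ and a sign $\pm$. Let $\kappa_1=\kappa-\sum_{i\ne j}(\xi_i+\eta_i)^2$ and $\kappa_2=\kappa'-\sum_{i\ne j}\xi_i^2$. Choose a real $\gamma\in C_c^\infty(\{(p,\kappa):p^2<\kappa\})$ such that $\gamma(p+\eta_j,\kappa_1)\gamma(p,\kappa_2)=1$ on $\mathcal K\times\mathcal K$. For $r\in\R$ put
$$
b=(\pm\mathsf v_j)_+^4\,\gamma(p+\eta_j,\kappa_1)\gamma(p,\kappa_2),\qquad\mathcal T_rY=\int e^{irp}\,bY\,dp,
$$
and
$$
\mathcal P=\int_0^\infty e^{-i\tau\Phi}\,\mathcal T_r^*\mathcal T_r\,e^{i\tau\Phi}\,d\tau\ge0 .
$$

The operator $\mathcal P$ acts in the variable $p$ only. Its kernel is
$$
e^{-ir(p-\tilde p)}\,\frac{\mathcal A}{0\pm i(p-\tilde p)},\qquad
\mathcal A=\frac{b(p)b(\tilde p)}{\bar{\mathsf v}},\qquad\bar{\mathsf v}=\pm\frac{\Phi(p)-\Phi(\tilde p)}{p-\tilde p}.
$$
On the support of $\mathcal A$, the function $\bar{\mathsf v}$ is smooth and $\bar{\mathsf v}\ge c(|\mathsf v_j(p)|+|\mathsf v_j(\tilde p)|)$. Hence $\mathcal A$ is a compactly supported $C^3$ function of the five variables $p,\tilde p,\eta_j,\kappa_1,\kappa_2$, and its Fourier transform is integrable. Convolution with $(0\pm ip)^{-1}$ is, up to a constant, the triangular truncation $\triangle$, which restricts a kernel $Y(y',\tilde y')$ to one side of the hyperplane $y'_j=\tilde y'_j$.

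Expanding $\mathcal A$ into exponentials, we see that $\mathcal PY$ is an integral, with bounded total mass, of operators $\triangle(U_1YU_2)U_3$. Here $U_1,U_2$ are unitary functions of $(D_{y'},\hK)$ and $U_3$ is a translation. In particular $\mathcal P$ is bounded on Hilbert--Schmidt operators. The rows of $U_1YU_2$ and of its adjoint have bounded norms, because $\|Y\|\le1$ and $\mathcal K$ is compact. The truncation multiplies each row by a projection. Consequently
$$
|\mathcal PY|_\infty+|(\mathcal PY)^*|_\infty\le C\qquad\text{uniformly in }r.
$$
Since
$$
\frac d{dt}\la Y,\mathcal PY\ra=\|\mathcal T_rY\|^2+2\re\la\mathcal PY,E_1+E_2^*\ra,
$$
while $\mathcal P\ge0$ and $Y(t_1)=0$, we obtain
\begin{equation}\label{smooth}
\int\|\mathcal T_rY\|^2dt\le C\int(|E_1|_1+|E_2|_1)\,dt .
\end{equation}

The Fourier transform of $Y(y',y')$ is a constant multiple of
$$
\int Y\,d\xi=\sum_{j,\pm}\int\Psi\,bY\,d\xi ,
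$$
where $\Psi$ is $(\sum_j\mathsf v_j^4)^{-1}$ times a function in $C_c^\infty(\mathcal O\times\mathcal O)$ equal to one on $\mathcal K\times\mathcal K$. Since $|\mathsf v|^{-10}$ is locally integrable in $\R^{11}$, we have $\int(|\Psi|^2+|\nabla_\xi\Psi|^2)\,d\xi\le C$ uniformly in $\eta,\kappa,\kappa'$. We write $\Psi$ as a Fourier integral in $\xi_j$ and use the Cauchy--Schwarz inequality to get
$$
\int\|Y(y',y')\|_2^2\,dy'\le C\sum_{j,\pm}\int\|\mathcal T_rY\|^2\frac{dr}{1+r^2}.
$$
The lemma now follows from \eqref{smooth}.
\end{proof}

\begin{prop}\label{noback}
If $U$ is unitary and satisfies \eqref{U}, then $\int\Tr\Delta_+U\,dt=o(M)$.
\end{prop}

\begin{proof}
\emph{Step 1.} Call a family $E(t)$ regular if $\int(\|E\|_1+|E|_1)\,dt=O(M)$. We claim that for real $\gamma\in C_c^\infty(\mathcal O)$ both $(1-a)\gamma J$ and
$$
E:=\gamma aq_0-m\gamma a=[\gamma,a]q_0+a[\gamma T,a]T-[\gamma m,a]-a(1-a)\gamma m
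$$
are regular.

Let $X$ be one of the commutators in this formula, with or without the factor $a$, or let $X=a(1-a)\gamma m$ or $X=(1-a)\gamma J$. Note that $\gamma=\gamma j_1(\hK)$. By Proposition \ref{J} and Lemma \ref{calc}, the kernel $X(t;y',y'+h)$ and all its spatial derivatives belong to $\fS$, with norms decreasing rapidly in $h$. Let $b_{y'}=(1-\Delta)^{-3}\delta_{y'}\in L^2(\R^{11})$. Integration by parts gives
$$
\|XB\|_1+|XB|_1\le C\sum_{|\alpha|\le12}\iint\|\partial^\alpha X(y',\tilde y')\,b_{\tilde y'}^*B\|_1\,dy'\,d\tilde y' .
$$
This settles the cases $B=1$ and $B=T$, in which $\la\hK\ra^{-1}B$ is uniformly bounded. For $B=q_0$, we write $\la\hK\ra^{-1}q_0$ as a uniformly bounded operator plus
$$
B_2=\la\hK\ra^{-1}T[a,\hK](\hK+i)^{-1}T .
$$
Here $\iint\|b_{\tilde y'}^*B_2\|_2^2\,d\tilde y'dt\le\int\|B_2\|_2^2\,dt=O(M)$, and the Cauchy--Schwarz inequality proves the claim.

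\emph{Step 2.} Let $\varepsilon>0$. By \eqref{dust}, there is a real $\gamma_0\in C_c^\infty(\mathcal O)$, independent of $d$, with $\int\|\Delta_+-\gamma_0\Delta_+\gamma_0\|_1\,dt\le\varepsilon M$. Put
$$
\gamma=\gamma_0(1+m)m^{-3/2},\quad\Sigma=a\gamma\hV\gamma a,\quad\rho=q_0(1+q_0)^{-1},\quad\tilde U=\rho U\rho .
$$
We have
$$
\rho a\gamma-a\gamma_0T^{-1}=(1+q_0)^{-1}E^*(1+m)^{-1}.
$$
By Step 1 and $\|\Gamma_2\|\le\theta_d$, it follows that $\int\|2A\rho\Sigma\rho-\gamma_0\Delta_+\gamma_0\|_1\,dt=o(M)$. It therefore suffices to prove that
\begin{equation}\label{goal}
\int\Tr\Sigma\tilde U\,dt=o(M).
\end{equation}
Note that $\|\tilde U\|\le1$, $\tilde U(t_0)=0$ and $\|\dot\rho\|_1\le\|T\dot aT\|_1$. Hence $\tilde U$ satisfies \eqref{U} as well.

\emph{Step 3.} Fix $\tau\ge1$ and solve
\begin{equation}\label{Y}
\dot Y=-i(q_0Y+Yq_0)+\tau(\Sigma Y+Y\Sigma)-\Sigma,\qquad Y(t_1)=0 .
\end{equation}
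If $\dot x_\pm=(\pm iq_0-\tau\Sigma)x_\pm$, then
$$
\la x_-(t),Y(t)x_+(t)\ra=\int_t^{t_1}\la x_-,\Sigma x_+\ra,\qquad2\tau\int_t^{t_1}\la x_\pm,\Sigma x_\pm\ra\le\|x_\pm(t)\|^2 .
$$
Thus $\|Y\|\le1/(2\tau)$. Differentiating $\|Y\|_2^2$, we also find
$$
\tau\int\bigl(\|\Sigma^{1/2}Y\|_2^2+\|Y\Sigma^{1/2}\|_2^2\bigr)dt\le I:=\Bigl|\int\Tr\Sigma Y\,dt\Bigr| .
$$
The function $\Tr Y\tilde U$ vanishes at $t_0$ and $t_1$. We integrate its derivative, in which the terms with $q_0$ cancel, and use $\int\Tr\Sigma\,dt=O(M)$. This gives
\begin{equation}\label{almost}
\Bigl|\int\Tr\Sigma\tilde U\,dt\Bigr|\le O(1)\Bigl(\frac M\tau+\sqrt{\tau MI}\Bigr),
\end{equation}
with a constant independent of $\tau$.

By \eqref{Y}, the family $\tilde Y=\gamma aYa\gamma$ satisfies $\dot{\tilde Y}+i(m\tilde Y+\tilde Ym)=E_1+E_2^*$, where $E_1$ and $E_2$ are sums of $E$, $\gamma\dot a\gamma'$-type terms and $\gamma a\Sigma$, multiplied on the right by uniformly bounded operators. More precisely, the middle terms have the left factor $\gamma\dot a$, which is regular by the argument of Step 1. Moreover $\int|\gamma a\Sigma|_1\,dt=O(M)$, because $\int|\hV\gamma|_1\,dt=O(M)$ and left multiplication by $a$ or $\gamma$ is bounded for $|\cdot|_1$. Lemma \ref{morawetz} yields
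$$
\iint\|\tilde Y(t;y',y')\|_2^2\,dy'dt=O(M).
$$
On the other hand $\int\|\hV\|_2^2\,dy=o(M)$ by \eqref{dust}. Therefore
$$
I=\Bigl|\iint\Tr\hV(t,y')\,\tilde Y(t;y',y')\,dy'dt\Bigr|=o(M).
$$
Since $\tau$ is arbitrary, \eqref{almost} implies \eqref{goal}.
\end{proof}

\section{P\'olya's inequality}\label{polya}

\begin{thm}\label{main}
There are $d_0\in\mathbb N$ and $c_0>0$ with the following property. If $d\ge d_0$ and $\Omega\subset\R^d$ is an open set of finite measure, then for every $\lambda\in\R$
$$
N(\lambda)\le\frac{|B_d|}{(2\pi)^d}\,e^{d\lambda}\bigl(|\Omega|-c_0P_\tau(\Omega)\bigr),\qquad\tau=\tfrac d2e^{-2\lambda}.
$$
\end{thm}

\begin{proof}
The inequality is invariant under $(\Omega,\lambda)\mapsto(r\Omega,\lambda-\log r)$, and it passes from the sets $\Omega\cap\{|x|<r\}$ to $\Omega$ as $r\to\infty$. If the theorem were false, there would thus be a sequence as in Section \ref{prelim} with
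\begin{equation}\label{contra}
\liminf_{d\to\infty}\frac{N-\omega|\Omega|}M\ge0 .
\end{equation}

Fix $A$. By \eqref{leak}, \eqref{weak} and Lemma \ref{geom}(ii), the nondecreasing functions
$$
\theta\mapsto\frac1M\int\Tr\Gamma\,1(\Gamma<\theta)K_+^6\,dy,\qquad0<\theta<\tfrac12,
$$
are bounded uniformly in $d$. Along a subsequence they converge at every rational $\theta$, and the limit function has a limit as $\theta\to0$. So we can choose $\theta$, and a sequence $\theta_d$ tending slowly to zero, such that
\begin{equation}\label{choice}
\int\Tr\Gamma_1K_+^6\,dy\le\int\Tr\Gamma_2K_+^6\,dy+\frac MA .
\end{equation}

Next we compare $\hV$ with $\Gamma_2$. Let $X=(1-\Gamma)\psi_0$. By Lemma \ref{gamma}, $X\bar\Gamma\equiv0$. Hence $XW\equiv KX$ and $Xj(W)^2\equiv j(K)^2X$. For $f\in C_c^\infty(0,\infty)$, Proposition \ref{J} then gives
$$
X\bigl(J^*f(\hK)J-f(K)\bigr)\equiv0 .
$$
We multiply by $\psi_0\Gamma_2(1-\Gamma)^{-1}$, whose norm tends to zero, and take traces. This shows that $\int\Tr\hV f(\hK)\,dy=\int\Tr\Gamma_2f(K)\,dy+o(M)$. Approximating $\kappa_+^5$ from below by such functions, which is possible uniformly in $d$ by \eqref{leak}, we get
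\begin{equation}\label{transfer}
\int\Tr\hV\hK_+^5\,dy\ge\int\Tr\Gamma_2K_+^5\,dy-o(M).
\end{equation}

Propositions \ref{berezin}, \ref{count} and \ref{noback}, together with \eqref{choice} and \eqref{transfer}, now give
$$
N-\omega|\Omega|\le\Bigl(-c+\frac CA+o_*(1)\Bigr)M+\int\Tr\Gamma_2\bigl(CK_+^6-12ALK_+^5\bigr)\,dy .
$$
The function $C\kappa_+^6-12AL\kappa_+^5$ is positive only for $\kappa>12AL/C$. By \eqref{leak} and Lemma \ref{geom}(ii), the last integral is therefore at most $Ce^{-cA}M$. The left side does not depend on $\ell,n,\delta,\Lambda$, and $c,C$ are absolute. For sufficiently large $A$ this contradicts \eqref{contra}.
\end{proof}

\begin{cor}\label{cor}
Let $d\ge d_0$ and let $\Omega\subset\R^d$ be a nonempty open set of finite measure. Then for all $k\ge1$ and all $s>0$
$$
\lambda_k(\Omega)>\frac1d\log\frac{(2\pi)^dk}{|B_d|\,|\Omega|},\qquad
\lambda_k^{(s)}(\Omega)>\Bigl(\frac{(2\pi)^dk}{|B_d|\,|\Omega|}\Bigr)^{2s/d}.
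$$
\end{cor}

\begin{proof}
Let $\lambda\downarrow\lambda_k(\Omega)$ in Theorem \ref{main} and note that $P_\tau(\Omega)>0$. Then apply \eqref{jensen}.
\end{proof}

\begin{rem}
By \eqref{LWbound}, the leading constant in Theorem \ref{main} cannot be lowered for any $\Omega$. For sets of finite perimeter, $P_\tau(\Omega)\sim\sqrt{\tau/\pi}\,\mathrm{Per}(\Omega)$ as $\tau\to0$, see \cite{MPPP}. The remainder is then of surface order $e^{(d-1)\lambda}$.
\end{rem}

\begin{rem}
Corollary \ref{cor} covers all fractional orders $s\in(0,1)$ at once, as well as the Dirichlet Laplacian and the polyharmonic operators. By \cite{KLS} we must have $d_0\ge3$. The smallest admissible value of $d_0$ remains open.
\end{rem}

\section{Appendix: Proof of the oscillation bound}

\begin{proof}[Proof of Lemma \ref{prufer}]
Suppose first that the space is finite-dimensional, the coefficients are smooth and $q>0$. Since $\la\dot f,q^{-1}\dot f\ra\le\|h\|^2$, the form
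$$
\int\bigl(\la\dot f,q^{-1}\dot f\ra-\la f,(q-\Delta)f\ra\bigr)dt
$$
with Dirichlet conditions has index at least $\dim\mathcal V$. Let
$$
\dot F=qG,\qquad\dot G=-(q-\Delta)F,\qquad F(t_0)=0,\quad G(t_0)=1 .
$$
By the Morse index theorem \cite{R}, the index equals $\sum_{t_0<t<t_1}\dim\ker F(t)$. As $F^*G=G^*F$, the matrix $U=(G+iF)(G-iF)^{-1}$ is unitary. It solves \eqref{riccati}, that is,
$$
-iU^*\dot U=\tfrac12(1+U)^*q(1+U)+\tfrac12(1-U)^*(q-\Delta)(1-U).
$$
The space $\ker(1-U)$ has the same dimension as $\ker F$, and on it the right side has the form of $2q>0$. So the continuous arguments of the eigenvalues of $U$, which start at zero, cross $2\pi\mathbb Z$ only upwards. Their sum at $t_1$ is therefore at least $2\pi\dim\mathcal V$. This sum equals
$$
\int\Tr(-iU^*\dot U)\,dt=\int\bigl(2\Tr q-\re\Tr\Delta(1-U)\bigr)\,dt .
$$

In the general case, compress $f$, $q$ and $\Delta$ by finite rank projections $P_k\to1$, extend them by zero, mollify them in $t$, and add a sufficiently small positive multiple of $P_k$ to $q$. Since $(x,q)\mapsto\la x,q^{-1}x\ra$ is jointly convex, the resulting functions satisfy $\int\la\dot f_k,q_k^{-1}\dot f_k\ra\,dt\le\int\|h\|^2dt$. The coefficients converge in $L^1$ for the trace norm, and $f_k\to f$ uniformly. So the first case applies for large $k$. By Gronwall's inequality the corresponding unitaries converge uniformly to the solution of \eqref{riccati}, and the bound passes to the limit.
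\end{proof}

\end{document}
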